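\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\Hyp}{\mathcal H}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\title{Hyperelliptic cycles and the group of separating twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

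\begin{document}
\maketitle

\begin{abstract}
The Johnson kernel $\K_g$ is generated by the Dehn twists about separating curves on a closed surface of genus $g$. We show that $\K_3$ is not finitely presented, and that it contains no nontrivial finitely presented normal subgroup of the mapping class group. For every $g\ge3$ we show that $H_{2g-4}(\K_g;\Q)$ is infinite-dimensional.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $\Sigma$ be a closed, oriented surface of genus $g\ge3$, with mapping class group $\Mod_g$. Our subject is the \emph{Johnson kernel} $\K_g$, the group generated by the Dehn twists about the vertices of the separating curve complex $\mathcal C^s(\Sigma)$. It lies in the \emph{Torelli group} $\I_g$, which is the kernel of the action of $\Mod_g$ on $H_1(\Sigma;\Z)$.

It is a basic problem to decide whether $\K_g$ is finitely presented; see \cite[\S5]{margalit}. We settle this in genus $3$, for the Johnson kernel and for all the normal subgroups below it.

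\begin{mainthm}[No finite presentations in genus 3]\label{thm:main}
The group $\K_3$ is not finitely presented. More generally, let $N$ be a nontrivial normal subgroup of $\I_3$ that is contained in $\K_3$. Then $N$ is not of type $\mathrm{FP}_2$, and in particular $N$ is not finitely presented.
\end{mainthm}

The obstruction is homological, and it exists in every genus.

\begin{mainthm}[Infinite homology below the top degree]\label{thm:homology}
For $g\ge3$, the vector space $H_{2g-4}(\K_g;\Q)$ is infinite-dimensional. The same holds for every subgroup of infinite index in $\I_g$ that contains $\K_g$.
\end{mainthm}

The cycles are built in \S\ref{sec:doubling} and \S\ref{sec:cycles}, and they are detected by intersecting them with the hyperelliptic locus. We record two consequences of the argument.

\begin{cor}\label{cor:filtration}
Let $g\ge3$, and let $N$ be a subgroup of infinite index in $\I_g$ that contains a term of the lower central series of $\I_g$. Then $H_j(N;\Q)$ is infinite-dimensional for some $j\le 2g-4$. In particular, no term of the Johnson filtration after $\I_g$ is of type $\mathrm{FP}_{2g-4}$.
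\end{cor}

\begin{cor}\label{cor:betti}
For $g\ge3$, the Betti numbers $b_{2g-4}(\Gamma)$ of the finite-index subgroups $\Gamma<\Mod_g$ are unbounded. The Picard groups of the finite covers $\T/\Gamma$ of the moduli space of genus-$3$ curves have unbounded rank.
\end{cor}

Here $\T$ denotes Teichm\"uller space.

\begin{rmk}[Earlier finiteness results]
Here is the context for Theorems \ref{thm:main} and \ref{thm:homology}.
\begin{itemize}
\item Dimca--Papadima \cite{DP} showed that $H_1(\K_g;\Q)$ is finite-dimensional for $g\ge4$. The group $\K_g$ is finitely generated for $g\ge12$ by Ershov--He \cite{EH}, and for $g\ge4$ by Church--Ershov--Putman \cite{CEP}. Gaifullin \cite{G-ab} showed that $H_1(\K_3;\Z)$ is finitely generated.
\item Bestvina--Bux--Margalit \cite{BBM} showed that $\K_g$ has cohomological dimension $2g-3$, and Gaifullin \cite{G-top} showed that $H_{2g-3}(\K_g;\Z)$ is not finitely generated. This is the closest earlier result. It does not bear on finite presentability when $g\ge3$.
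\item Gaifullin recently proved that $H_k(\I_g;\Z)$ is finitely generated for $k\le g-2$ \cite{G-stable}, and that $H_2(\I_3;\Z)$ is finitely generated \cite{G-three}.
\end{itemize}
Thus the second homology groups of $\I_3$ and $\K_3$ behave in opposite ways. Theorem \ref{thm:homology} also supplies the one missing degree for $\K_3$: the group $H_k(\K_3;\Z)$ fails to be finitely generated exactly when $k=2$ or $k=3$.
\end{rmk}

\begin{rmk}[The separating curve complex]
The rigidity of $\mathcal C^s(\Sigma)$ was proved by Brendle--Margalit \cite{BM} as a tool for studying $\K_g$. Huang--Tshishiku \cite{HT} found a finite rigid subcomplex, built from a chain of curves that is invariant under a hyperelliptic involution, and asked whether it is homologically nontrivial. We start from the same configuration, but we use it to produce homology of the group. Our cycles are supported on the two planar halves of $\Sigma$ that are called $\Sigma_e^\pm$ in \cite[\S3]{HT}.
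\end{rmk}

We do not decide whether $\K_g$ is finitely presented for $g\ge4$. Our results suggest two questions.

\begin{qu}
Is $H_k(\K_g;\Q)$ finite-dimensional for all $k\le 2g-5$?
\end{qu}

\begin{qu}
Do intersection numbers with the hyperelliptic locus detect all of $H_2(\K_3;\Q)$, apart from a finite-dimensional subspace?
\end{qu}

\subsection{Strategy of the proof}

The hyperelliptic locus has real codimension $2g-4$. Its preimage in the manifold $\T/\K_g$ has infinitely many components, and the free abelian group $\I_g/\K_g$ permutes them freely. A compact cycle meets only finitely many of them. So if a single cycle has nonzero intersection number with a single component, then its translates span an infinite-dimensional space.

\paragraph{Step 1 (the hyperelliptic locus as a diagonal).}
Write $\Sigma$ as the union of two spheres with $g+1$ holes. This gives a map $\widehat M\times\widehat M\to\T/\K_g$, where $\widehat M$ is an infinite cover of the moduli space $\mathcal M_{0,g+1}$. We show that the preimage of one component of the hyperelliptic locus is exactly the diagonal (Proposition \ref{prop:diagonal}).

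\paragraph{Step 2 (cycles that cross the diagonal).}
An Euler characteristic argument shows that the intersection form on the middle homology of $\widehat M$ is nonzero (Proposition \ref{prop:cycles}). The product of two classes with nonzero intersection is the cycle we want. Theorem \ref{thm:homology} and the corollaries follow in \S\ref{sec:consequences}.

\paragraph{Step 3 (passing to an arbitrary normal subgroup).}
A normal subgroup $N$ as in Theorem \ref{thm:main} need not carry any of these cycles. Instead we regard the hyperelliptic locus as a nonzero twisted class in the second cohomology of $\I_3$. If $N$ were of type $\mathrm{FP}_2$, the spectral sequence of $N\triangleleft\I_3$ would leave no room for this class. The main input is a vanishing theorem for first cohomology (Proposition \ref{prop:H1}).

\begin{rmk}[Sources of the methods]
Detecting homology by intersecting with fixed sets of involutions is a method of Millson--Raghunathan \cite{MR} for arithmetic groups. The hyperelliptic locus is central to Hain's study \cite{hain} of $\I_3$. Step 2 adapts the generic vanishing theorem for hyperplane complements; compare \cite{AK,DJL}. The fixed point argument in Step 3 is modelled on Brown's description \cite{brown} of the Bieri--Neumann--Strebel invariant, an invariant that also underlies \cite{EH,CEP}.
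\end{rmk}

\section{Background and terminology}\label{sec:background}

We fix $g\ge3$, set $m=g-2$, and drop the subscript from $\Mod$, $\I$ and $\K$. Standard facts about mapping class groups and Teichm\"uller space can be found in \cite{FM}.

\subsection{The Johnson homomorphism}

Let $H=H_1(\Sigma;\Z)$, with intersection form $\langle\cdot,\cdot\rangle$ and symplectic element $\omega\in\wedge^2H$. We use the same symbol for an oriented curve and its homology class. The group
\[\Lambda=\wedge^3H/(\omega\wedge H)\]
is free abelian of rank $n=\binom{2g}{3}-2g$, and $\Lambda\otimes\C$ is an irreducible representation of $\Sp_{2g}(\C)$. The group $\I$ is torsion-free.

\begin{thm}[Johnson \cite{J0,J}]\label{thm:johnson}
The group $\I$ is finitely generated. There is a $\Mod$-equivariant surjection $\tau:\I\to\Lambda$ with kernel $\K$, and it induces an isomorphism on rational first homology. Suppose that the nonseparating curves $\gamma,\gamma'$ bound a subsurface of genus $k$, where $1\le k\le g-2$, and let $a_1,b_1,\dots,a_k,b_k$ be a symplectic system of curves in that subsurface. Then
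\[\tau(T_\gamma T_{\gamma'}^{-1})=\pm\,\gamma\wedge\sum_{i=1}^k a_i\wedge b_i,\]
and this element of $\Lambda$ is nonzero.
\end{thm}

\subsection{Hyperelliptic involutions}

Let $\Hyp\subset\Mod$ be the conjugacy class of hyperelliptic involutions, and fix $\iota\in\Hyp$. It acts by $-1$ on $H$, and so also on $\Lambda$. For a subgroup $N<\Mod$, we write $\Hyp/N$ for the set of orbits under conjugation by $N$. By A'Campo \cite{acampo}, the centralizer of $\iota$ has image of finite index in $\Sp_{2g}(\Z)$. Equivalently, $\Hyp/\I$ is finite.

For $f\in\Mod$ define
\[\kappa(f)=\tau(f\iota f^{-1}\iota)\in\Lambda.\]
This is a version of Morita's extension \cite{morita} of $\tau$. The equivariance of $\tau$ gives
\begin{equation}\label{eqn:kappa}
\kappa(ff')=\kappa(f)+f\cdot\kappa(f'),\qquad\text{and}\qquad \kappa(f)=2\tau(f)\ \text{ for }f\in\I.
\end{equation}

\begin{lem}\label{lem:free}
If $f\iota f^{-1}$ is conjugate to $\iota$ by an element of $\K$, then $\kappa(f)=0$. The group $\Lambda=\I/\K$ acts freely on $\Hyp/\K$.
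\end{lem}

\begin{proof}
The value $\kappa(f)$ depends only on $f\iota f^{-1}$, and $\kappa$ vanishes on $\K$ by (\ref{eqn:kappa}). This gives the first statement. If moreover $f\in\I$, then $2\tau(f)=0$, so $f\in\K$. Since $\iota$ was arbitrary, the action is free.
\end{proof}

\subsection{The hyperelliptic class}

The fixed set $\T_\iota\subset\T$ of $\iota$ is a connected complex submanifold of dimension $2g-1$, so it has complex codimension $m$. A Riemann surface has at most one hyperelliptic involution, and $\Mod$ acts properly. Therefore the fixed sets of the elements of $\Hyp$ are the components of a closed complex submanifold $\T^{\rm hyp}\subset\T$.

By the Thom isomorphism, $H_j(\T,\T\setminus\T^{\rm hyp};\Z)$ vanishes for $j<2m$, and for $j=2m$ it is the free abelian group $\Z[\Hyp]$. The identity map of $\Z[\Hyp]$ thus defines a class in the equivariant cohomology group $H^{2m}_{\Mod}(\T,\T\setminus\T^{\rm hyp};\Z[\Hyp])$. Since $\T$ is contractible, its image in absolute cohomology is a class
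\[h\in H^{2m}(\Mod;\Z[\Hyp]),\]
which we call the \emph{hyperelliptic class}. For each subgroup $N<\Mod$, cap product with $h$ is a linear map
\[h_N:H_{2m}(N;\Q)\longrightarrow H_0(N;\Q[\Hyp])=\Q[\Hyp/N].\]
These maps are natural for inclusions of subgroups, and $h_N$ is equivariant under the normalizer of $N$. If $N$ is torsion-free, the coefficient of the orbit $[\iota]$ in $h_N(z)$ is the intersection number of $z$ with the image of $\T_\iota$ in the manifold $\T/N$.

\section{Doubling a sphere with holes}\label{sec:doubling}

Join the $2g+2$ branch points of $\Sigma/\langle\iota\rangle$ in pairs by disjoint arcs. The preimages of these arcs are curves $c_0,\dots,c_g$, and $\iota$ preserves each of them. They cut $\Sigma$ into two spheres with $g+1$ holes, $R$ and $R'=\iota(R)$. Orient the $c_i$ as the boundary of $R$. They span a Lagrangian summand $L\subset H$, and the only relation among them is $\sum c_i=0$.

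Let $\Mod(R)$ be the mapping class group of $R$ relative to its boundary, and let $P$ be the pure mapping class group of the sphere with $g+1$ punctures. Then $\Mod(R)\cong P\times\Z^{g+1}$, where the second factor is generated by the boundary twists. We fix such a splitting and regard $P$ as a subgroup of $\Mod$. Define
\[\rho:P\times P\to\Mod,\qquad \rho(u,v)=u\cdot\iota v\iota.\]
A mapping class that preserves $R$ and each $c_i$ can be written uniquely as $\rho(u,v)\,t$, where $t$ is a product of powers of the $T_{c_i}$. Such a $t$ commutes with $\iota$ and with the image of $\rho$.

The group $\Mod(R)$ is generated by twists about curves with classes in $L$. It therefore acts trivially on $L$ and on $H/L$, and its image in $\Sp_{2g}(\Z)$ is free abelian. In particular $[P,P]\subset\I$. We set
\[P_0=P\cap\K\qquad\text{and}\qquad G=P/P_0.\]

\paragraph{Conjugates of $\iota$.} We first determine which elements of $P$ fix the class $[\iota]\in\Hyp/\K$.

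\begin{lem}\label{lem:stabilizer}
If $u\in P$ and $\kappa(u)=0$, then $u\in P_0$.
\end{lem}

\begin{proof}
It is enough to show that $u\in[P,P]$. For then $u\in\I$, and (\ref{eqn:kappa}) gives $\tau(u)=0$.

Let $e_0,\dots,e_g$ be the standard basis of $\Z^{g+1}$. The map $v\mapsto\sum_i\langle c_i,v\rangle e_i$ identifies $H/L$ with the lattice of vectors whose coordinates sum to zero. The element $\omega$ lies in $L\wedge H$, and its image in $L\otimes H/L$ is $\sum_{j=0}^g c_j\otimes e_j$. Let $W$ be the image of $\wedge^2L\wedge H$ in $\Lambda$, and let $\overline W$ be the quotient of $W$ by the image of $\wedge^3L$. Since $v\wedge\omega$ lies in $\wedge^2L\wedge H$ only when $v\in L$, we have
\[\overline W=(\wedge^2L\otimes H/L)\Big/\Big\{\sum_j (v\wedge c_j)\otimes e_j\ :\ v\in L\Big\}.\]
The group $\Mod(R)$ preserves $W$ and acts trivially on $\overline W$.

As generators of $\Mod(R)$ we may take the boundary twists and twists about curves $\gamma_{ij}$, for $0\le i<j\le g$, where $\gamma_{ij}$ bounds a pair of pants with $c_i$ and $c_j$. We have $\kappa(T_{c_i})=0$. The curves $\gamma_{ij}$ and $\iota(\gamma_{ij})$ bound a subsurface of genus $1$. It contains a curve $d_{ij}$ that crosses $c_i$ and $c_j$ once each, and the image of $d_{ij}$ in $H/L$ is $\pm(e_i-e_j)$. By Theorem \ref{thm:johnson},
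\[\kappa(T_{\gamma_{ij}})=\tau\big(T_{\gamma_{ij}}T_{\iota(\gamma_{ij})}^{-1}\big)=\pm\,c_i\wedge c_j\wedge d_{ij}\in W.\]
By (\ref{eqn:kappa}), $\kappa$ therefore induces a homomorphism $\bar\kappa:H_1(P;\Z)\to\overline W$. Its image is spanned by the elements $w_{ij}=(c_i\wedge c_j)\otimes(e_i-e_j)$.

{\it Claim.} The linear relations among the $w_{ij}$ in $\overline W\otimes\Q$ form a space of dimension at most $g+1$.

The group $H_1(P;\Z)$ is free abelian of rank $\binom{g+1}{2}-(g+1)$. So the claim implies that $\bar\kappa$ is injective, and the lemma follows.

{\it Proof of Claim.} Suppose that $\sum_{i<j}n_{ij}w_{ij}=\sum_j(v\wedge c_j)\otimes e_j$, where $v=\sum_j v_jc_j$. Put $n_{ji}=n_{ij}$. Comparing the coefficients of $e_i$ gives
\[c_i\wedge\Big(v+\sum_{j\ne i}n_{ij}c_j\Big)=0.\]
The only relation among the $c_j$ is that their sum is zero. Hence there are numbers $s_i$ with $n_{ij}+v_j=s_i$ for all $j\neq i$. Since $n_{ij}=n_{ji}$, the number $s=s_i+v_i$ is independent of $i$. Thus $n_{ij}=(s/2-v_i)+(s/2-v_j)$, and such arrays depend linearly on $g+1$ parameters.
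\end{proof}

\paragraph{The doubling map.} Choose $\ell>0$ so small that distinct simple closed geodesics of length at most $\ell$ on a hyperbolic surface are always disjoint. Let $X\cong\R^{2m}$ be the Teichm\"uller space of hyperbolic structures on $R$ with geodesic boundary components of length $\ell$. The group $P$ acts freely and properly on $X$, preserving orientation.

Let $\T(\ell)\subset\T$ be the submanifold on which every $c_i$ has length $\ell$. Restricting a metric to $R$ and $R'$, and identifying $R'$ with $R$ by $\iota$, gives a map
\[\pr:\T(\ell)\to X\times X.\]
The twist flows along the $c_i$ make this a principal $\R^{g+1}$-bundle. The group $P\times P$ acts on the bundle through $\rho$, and it acts freely and properly on the base. Hence there is a smooth $\rho$-equivariant section
\[\Phi:X\times X\to\T(\ell).\]
Put $\widehat M=X/P_0$. Since $\rho(P_0\times P_0)\subset\K$, the section descends to a map
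\[\phi:\widehat M\times\widehat M\to\T/\K.\]

\begin{prop}\label{prop:diagonal}
Let $Z$ be the image of $\T_\iota$ in $\T/\K$. Then $\phi$ is transverse to $Z$, and $\phi^{-1}(Z)$ is the diagonal of $\widehat M\times\widehat M$.
\end{prop}

\begin{proof}
The involution $\iota$ preserves $\T(\ell)$ and covers the interchange of the factors of $X\times X$. It commutes with the twist flows. On a fiber over the diagonal it is therefore a translation of order at most $2$, so it is the identity. Thus $\Phi^{-1}(\T_\iota)$ is the diagonal of $X\times X$.

At a point of the diagonal, suppose that $d\Phi(\xi,\xi')$ is tangent to $\T_\iota$. Then this vector is fixed by $d\iota$, and applying $d\pr$ gives $\xi=\xi'$. So $d\Phi$ injects the normal space of the diagonal into the normal space of $\T_\iota$. Both have real dimension $2m$, and hence $\Phi$ is transverse to $\T_\iota$.

{\it Claim.} If $\iota'\in\Hyp$ fixes a point of $\T(\ell)$, then $\iota'=u\iota u^{-1}$ for some $u\in P$.

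Assume the claim, and suppose in addition that $\iota'$ is conjugate to $\iota$ by an element of $\K$. Lemmas \ref{lem:free} and \ref{lem:stabilizer} show that $u\in P_0$. By equivariance, $\Phi$ is transverse to $\T_{\iota'}$, with preimage $\{(ux,x):x\in X\}$. This set projects onto the diagonal of $\widehat M\times\widehat M$, and the proposition follows.

{\it Proof of Claim.} Realize $\iota'$ as an isometry. The geodesic $\iota'(c_i)$ has length $\ell$, so it is equal to or disjoint from each $c_j$. Its homology class is $-c_i$. A nonperipheral curve in $R$ or $R'$ has class $\pm\sum_{j\in J}c_j$ with $2\le|J|\le g-1$, and this is never $\pm c_i$. Also $c_j\ne\pm c_i$ for $j\neq i$. So $\iota'$ preserves each $c_i$ and reverses its orientation, and therefore it interchanges $R$ and $R'$.

It follows that $\iota'=\rho(u,v)\,t\,\iota$, where $t$ is a multitwist about the $c_i$. Squaring gives $1=\rho(uv,vu)\,t^2$. Hence $v=u^{-1}$ and $t=1$, and $\iota'=\rho(u,u^{-1})\,\iota=u\iota u^{-1}$.
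\end{proof}

\section{The hyperelliptic class is nonzero on $\K$}\label{sec:cycles}

\begin{prop}\label{prop:cycles}
There are classes $a,b\in H_m(\widehat M;\Z)$ with intersection number $a\cdot b\neq0$.
\end{prop}

\begin{proof}
The group $G$ is an extension of a finitely generated free abelian subgroup of $\Sp_{2g}(\Z)$ by a subgroup of $\Lambda$. It is thus poly-$\Z$, and $\Z G$ is a Noetherian domain. Let $\D$ be its skew field of fractions, which is flat over $\Z G$.

Let $\gamma$ be a nonperipheral curve in $R$, and let $t_\gamma\in P$ be the corresponding Dehn twist. As an element of $\Mod$, it is the product of $T_\gamma$ and a multitwist about the $c_i$. So $\kappa(t_\gamma)=\tau(T_\gamma T_{\iota(\gamma)}^{-1})$, which is nonzero by Theorem \ref{thm:johnson}. Hence $t_\gamma\notin\K$, and $t_\gamma-1$ is invertible in $\D$.

The space $X$ is equivariantly homeomorphic to the Teichm\"uller space of the sphere with $g+1$ punctures. So $X/P\cong\mathcal M_{0,g+1}$ is the interior of a compact oriented $2m$-manifold $\overline M$. The boundary of the universal cover of $\overline M$ admits an equivariant map to the curve complex $\mathcal C(R)$ that is a homotopy equivalence; see \cite[\S5]{ivanov}. (When $g=3$, the complex $\mathcal C(R)$ is discrete.) Consequently
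\[H_*(\partial\overline M;\D)\cong H^P_*(\mathcal C(R);\D).\]
If $\gamma$ is a vertex of a simplex $\sigma$ of $\mathcal C(R)$, then $t_\gamma$ is central in the stabilizer $P_\sigma$. Multiplication by $t_\gamma-1$ is then an automorphism of the $P_\sigma$-module $\D$ that induces zero on homology. Thus $H_*(P_\sigma;\D)=0$ for every $\sigma$, and we conclude that $H_*(\partial\overline M;\D)=0$.

By Poincar\'e--Lefschetz duality, the equivariant intersection pairing
\[H_j(\overline M;\D)\times H_{2m-j}(\overline M;\D)\to\D\]
is now perfect for every $j$. Forgetting points exhibits $\mathcal M_{0,g+1}$ as an iterated bundle whose fibers are spheres with $3,4,\dots,g$ punctures. It therefore has the homotopy type of a finite $m$-dimensional complex with Euler characteristic $(-1)^m m!$. So $H_j(\overline M;\D)$ vanishes for $j>m$, and by duality it vanishes for $j<m$. It follows that $H_m(\overline M;\D)$ has dimension $m!$ over $\D$, and that the pairing on it is nonzero.

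By flatness, $H_m(\overline M;\D)$ is spanned by the image of $H_m(\widehat M;\Z)$. On such classes the pairing is $\sum_{u\in G}(a\cdot ub)\,u$. Hence $a\cdot ub\ne0$ for some $a$, $b$ and $u$, and we replace $b$ by $ub$.
\end{proof}

\begin{cor}\label{cor:nonzero}
There is a class $z\in H_{2m}(\K;\Q)$ such that $[\iota]$ has nonzero coefficient in $h_\K(z)$.
\end{cor}

\begin{proof}
Take $z=\phi_*(a\times b)$. By Proposition \ref{prop:diagonal}, its intersection number with $Z$ equals, up to sign, the intersection number of $a\times b$ with the diagonal. That number is $\pm\,a\cdot b$.
\end{proof}

When $g=3$, the classes $a$ and $b$ are represented by elements of $P_0$. The cycle $z$ is then a torus, given by two commuting elements of $\K$ that are supported on complementary four-holed spheres.

\section{Subgroups that contain the Johnson kernel}\label{sec:consequences}

Corollary \ref{cor:nonzero} and Lemma \ref{lem:free} already show that $H_{2m}(\K;\Q)$ contains a free $\Q[\Lambda]$-module of rank one. For larger subgroups we use the following special case of a theorem from \cite{DP}.

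\begin{thm}[Dimca--Papadima]\label{thm:DP}
A proper Zariski closed subset of $\Hom(\Lambda,\C^*)$ that is invariant under a finite-index subgroup of $\Sp_{2g}(\Z)$ is finite.
\end{thm}

By Lemma \ref{lem:free} we may identify $\Lambda$ with the orbit $\Lambda\cdot[\iota]\subset\Hyp/\K$. Discarding the other orbits gives a projection $\Q[\Hyp/\K]\to\Q[\Lambda]$. Let $\mathfrak a\subset\Q[\Lambda]$ be the image of $h_\K$ followed by this projection.

\begin{lem}\label{lem:cofinite}
The subspace $\mathfrak a$ has finite codimension in $\Q[\Lambda]$.
\end{lem}

\begin{proof}
It is an ideal because $h_\K$ is $\Lambda$-equivariant, and it is nonzero by Corollary \ref{cor:nonzero}. The centralizer of $\iota$ preserves the orbit $\Lambda\cdot[\iota]$ and acts on it by the linear action on $\Lambda$. So $\mathfrak a$ is invariant under a finite-index subgroup of $\Sp_{2g}(\Z)$. By Theorem \ref{thm:DP} its zero set is finite, and hence $\Q[\Lambda]/\mathfrak a$ is finite-dimensional.
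\end{proof}

Let $C$ denote the codimension of $\mathfrak a$.

\begin{proof}[Proof of Theorem \ref{thm:homology}]
Let $\K<N<\I$, with $N$ of infinite index. The $\Lambda$-orbit of $[\iota]$ in $\Hyp/N$ is the infinite set $\Lambda/\tau(N)$. Compose $h_N$ with the projection to $\Q[\Lambda/\tau(N)]$. By naturality, the image contains the image of $\mathfrak a$, so it has codimension at most $C$. Hence $H_{2m}(N;\Q)$ is infinite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:filtration}]
The group $N$ is the preimage of a subgroup of a finitely generated nilpotent quotient of $\I$. In a finitely generated nilpotent group, a subgroup has finite index if its image in the abelianization does. So $N\K$ has infinite index in $\I$, by Theorem \ref{thm:johnson}. Moreover, there is a finite subnormal series from $N$ to $N\K$ with cyclic quotients.

Suppose that $H_j(N;\Q)$ is finite-dimensional for all $j\le2m$. Applying the Lyndon--Hochschild--Serre spectral sequence along the series, we find that the same is true of $N\K$. This contradicts Theorem \ref{thm:homology}.
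\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
For $q\ge1$ let $\I(q)=\tau^{-1}(q\Lambda)$. This is a normal subgroup of $\Mod$, and $\Hyp/\I(q)$ is finite. Let $\Gamma_q$ be the kernel of the action of $\Mod$ on this finite set. Then $\Gamma_q$ has finite index, it contains $\I(q)$, and $\Hyp/\Gamma_q=\Hyp/\I(q)$. As in the proof of Theorem \ref{thm:homology}, the image of $h_{\Gamma_q}$ projects onto a subspace of codimension at most $C$ in $\Q[\Lambda/q\Lambda]$. Therefore
\[b_{2g-4}(\Gamma_q)\ge q^n-C.\]
When $g=3$, the coordinates of $h_{\Gamma_q}$ are, up to nonzero rational factors, the cohomology classes of the components of the hyperelliptic divisor in $\T/\Gamma_q$. So these divisors span a subspace of dimension at least $q^{14}-C$ in the rational Picard group.
\end{proof}

\section{Normal subgroups for $g=3$}\label{sec:genus3}

From now on $g=3$, so that $h\in H^2(\Mod;\Z[\Hyp])$. We say that an $\I$-module $A$ is \emph{graded} if it has a decomposition
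\[A=\bigoplus_{\lambda\in\Lambda}A_\lambda\qquad\text{with}\qquad f\cdot A_\lambda=A_{\lambda+\tau(f)}\ \text{ for all }f\in\I.\]
Theorem \ref{thm:main} rests on the following two statements.

\begin{prop}\label{prop:H1}
If $A$ is a graded $\I$-module, then $H^0(\I;A)=H^1(\I;A)=0$.
\end{prop}

\begin{lem}\label{lem:orbits}
A nontrivial normal subgroup of $\I$ has no finite orbit on $\Hyp$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $N$ is of type $\mathrm{FP}_2$. Then $H^q(N;-)$ commutes with direct sums for $q\le2$, as one sees from a resolution that is finitely generated in degrees at most $2$. Since $N\subset\K$, we obtain
\[H^q(N;\Z[\Hyp])=\bigoplus_{O\in\Hyp/\K}H^q(N;\Z[O])\qquad(q\le2).\]
The group $\I$ permutes the summands according to its action on $\Hyp/\K$. By Lemma \ref{lem:free} there is a $\Lambda$-equivariant map $\Hyp/\K\to\Lambda$, so these $\I$-modules are graded. Consider the spectral sequence
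\[E_2^{p,q}=H^p\big(\I/N;H^q(N;\Z[\Hyp])\big)\ \Longrightarrow\ H^{p+q}(\I;\Z[\Hyp]).\]
Lemma \ref{lem:orbits} gives $H^0(N;\Z[\Hyp])=0$, so $E_2^{2,0}=0$. Proposition \ref{prop:H1} gives $E_2^{0,2}=0$. Inflation from $\I/N$ to $\I$ is injective in degree $1$, so the proposition also gives $E_2^{1,1}=0$. Hence $H^2(\I;\Z[\Hyp])=0$. But $h$ restricts nontrivially to $\K$ by Corollary \ref{cor:nonzero}, so it restricts nontrivially to $\I$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:orbits}]
Suppose that $N\triangleleft\I$ has a finite orbit, say that of $\iota$, and let $f\in N$. A curve in $\Sigma/\langle\iota\rangle$ that surrounds four of the eight branch points lifts to a bounding pair whose curves are interchanged by $\iota$. The associated bounding pair map $b\in\I$ satisfies $b\iota b^{-1}=b^2\iota$. Since $b$ normalizes $N$, the $N$-orbit of $b^2\iota$ is finite too. So a nonzero power of $f$ commutes with $\iota$ and $b^2\iota$. It then commutes with $b^2$, and so it preserves the bounding pair.

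Choose finitely many such curves that fill the quotient orbifold. Their lifts fill $\Sigma$, and a nonzero power of $f$ fixes all of these lifts. Thus $f$ has finite order, and so $f=1$.
\end{proof}

\subsection{Pushing a handle}

A separating curve $\delta\subset\Sigma$ bounds a one-holed torus on one side and a subsurface $S$ of genus $2$ on the other. Collapsing the torus gives a closed surface $\overline S$ with a marked point $p$. Let $\pi_\delta\subset\I$ be the kernel of the map $\Mod(S)\to\Mod(\overline S)$. By the Birman exact sequence, $\pi_\delta$ is a central extension of $\pi_1(\overline S,p)$ by $\langle T_\delta\rangle$.

The lifts to $\pi_\delta$ of a simple loop $x$ are the elements $T_\varepsilon T_{\varepsilon'}^{-1}T_\delta^k$, where $\varepsilon,\varepsilon'$ are the boundary curves of a neighborhood of $x$, suitably ordered. By Theorem \ref{thm:johnson}, the restriction of $\tau$ to $\pi_\delta$ factors through an injective map $H_1(\overline S;\Z)\to\Lambda$.

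\begin{lem}\label{lem:chain}
Let $\chi:\Lambda\to\R$ be an injective homomorphism. There are elements $x_1,\dots,x_5\in\pi_\delta$ with $\tau(x_i)\neq0$ that generate $\pi_\delta$ together with $T_\delta$, and that have the following property. For each $i\in\{1,2,3,4\}$ there is a relation
\[a_ib_ia_i^{-1}b_i^{-1}=t_i'\,t_i,\qquad a_i\in\{x_i^{\pm1}\},\quad b_i\in\{x_{i+1}^{\pm1}\},\quad t_i,t_i'\in\K,\]
in which $t_i$ commutes with $x_i$, the element $t_i'$ commutes with some $x_j$, and $\chi(\tau(a_i))>0$.
\end{lem}

\begin{proof}
Take a chain of five curves on $\overline S$. Join its four intersection points by an arc that runs along the second, third and fourth curves, and collapse this arc to $p$. We obtain five nonseparating simple loops that meet only at $p$. Two of them cross at $p$ exactly when they are consecutive. The first four have a disk as their complement, so they generate $\pi_1(\overline S,p)$ and give a basis of $H_1(\overline S;\Z)$. Let $x_1,\dots,x_5$ be lifts of the loops to $\pi_\delta$.

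Fix $i\le4$, and choose $j$ so that the $j$th loop is different from, and crosses neither of, the $i$th and $(i+1)$st loops. For $i=1,2,3,4$ we may take $j=4,5,1,1$, respectively. The $i$th and $(i+1)$st loops divide a neighborhood of $p$ into four sectors, and both ends of the $j$th loop lie in one sector.

Drag the boundary of a regular neighborhood of the $i$th and $(i+1)$st loops to $p$ through that sector. The result is a separating simple loop $w$, with these two loops on one side and the $j$th loop on the other. For suitable $a_i\in\{x_i^{\pm1}\}$ and $b_i\in\{x_{i+1}^{\pm1}\}$, the commutator $a_ib_ia_i^{-1}b_i^{-1}$ is a lift of $w^{\pm1}$. Pushing $w$ off itself in the two directions gives separating curves $\varepsilon$ and $\varepsilon'$. Here $\varepsilon$ is disjoint from the $i$th loop, and $\varepsilon'$ is disjoint from the $j$th loop. So the relation holds with $t_i=T_\varepsilon^{\pm1}T_\delta^k$ and $t_i'=T_{\varepsilon'}^{\mp1}$.

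It remains to arrange the inequalities. The classes of $a_1,\dots,a_4$ form a basis of $H_1(\overline S;\Z)$. So the functionals that are positive on all four form a nonempty open cone $U\subset H^1(\overline S;\R)$. Let $v\in H^1(\overline S;\R)$ be the nonzero functional induced by $\chi\circ\tau$. Choose a primitive integral class $u\in U$ with $\langle u,v\rangle\neq0$. Then $v+k\langle u,v\rangle u\in U$ for some integer $k$, so the $\Sp_4(\Z)$-orbit of $v$ meets $U$. The inequalities therefore hold after we conjugate all our elements by a suitable element of $\Mod(S)$.
\end{proof}

\subsection{Vanishing of first cohomology}

\begin{proof}[Proof of Proposition \ref{prop:H1}]
The group $\I$ acts on the product $\prod_\lambda A_\lambda$. The support of an invariant element is invariant under translation, so it is empty or all of $\Lambda$. In particular $H^0(\I;A)=0$.

Let $z:\I\to A$ be a cocycle, and fix an injective homomorphism $\chi:\Lambda\to\R$. Let $A^\chi\subset\prod_\lambda A_\lambda$ consist of the elements $v$ such that $\chi$ is bounded above on $\supp v$. The formula
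\[d(v,v')=\exp\big(\sup\chi(\supp(v-v'))\big),\]
with $d(v,v)=0$, defines a complete ultrametric on $A^\chi$. Consider the affine action $f*v=f\cdot v+z(f)$. Under this action, $f$ multiplies all distances by $r(f)=e^{\chi(\tau(f))}$. In particular $\K$ acts by isometries.

If $\tau(f)\ne0$, then $f$ or $f^{-1}$ is a contraction. So $f$ has a unique fixed point $\alpha(f)$, and the centralizer of $f$ fixes this point. The ultrametric inequality gives
\begin{equation}\label{eqn:displacement}
d(f*v,v)=\max(1,r(f))\cdot d(v,\alpha(f)).
\end{equation}
Suppose that $\tau(a)$ and $\tau(b)$ are nonzero, and write $\alpha=\alpha(a)$. Using (\ref{eqn:displacement}) twice, we compute
\begin{align}
d(aba^{-1}b^{-1}*\alpha,\alpha)
&=r(a)\,r(b)\cdot d(a^{-1}b^{-1}*\alpha,\ b^{-1}*\alpha)\notag\\
&=\max(1,r(a))\,r(b)\cdot d(b^{-1}*\alpha,\alpha)\notag\\
&=\max(1,r(a))\max(1,r(b))\cdot d(\alpha(a),\alpha(b)).\label{eqn:commutator}
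\end{align}

{\it Claim 1.} For each separating curve $\delta$, the group $\pi_\delta$ has a unique fixed point $\alpha_\delta\in A^\chi$.

Take $x_1,\dots,x_5$ as in Lemma \ref{lem:chain}, and put $\alpha_i=\alpha(x_i)$ and $D=\max_i d(\alpha_i,\alpha_{i+1})$. By the ultrametric inequality, any two of the $\alpha_i$ are at distance at most $D$. The element $t_i$ fixes $\alpha_i$, and $t_i'$ is an isometry that fixes some $\alpha_j$. So (\ref{eqn:commutator}) gives
\[r(a_i)\cdot d(\alpha_i,\alpha_{i+1})\le d(t_i't_i*\alpha_i,\alpha_i)=d(t_i'*\alpha_i,\alpha_i)\le d(\alpha_i,\alpha_j)\le D.\]
Since $r(a_i)>1$ for each $i$, this forces $D=0$. Thus the $x_i$ have a common fixed point. The central element $T_\delta$ fixes it as well, which proves the claim.

{\it Claim 2.} The group $\I$ has a fixed point $\alpha_\chi\in A^\chi$.

Let $\delta,\delta'$ be adjacent vertices of $\mathcal C^s(\Sigma)$. The subsurface between them is a two-holed torus. It contains curves $e,e'$ that cut it into two pairs of pants, one bounded by $e,e',\delta$ and the other by $e,e',\delta'$. The bounding pair map $T_eT_{e'}^{-1}$ lies in $\pi_\delta\cap\pi_{\delta'}$ and has nonzero image under $\tau$. It has only one fixed point, so $\alpha_\delta=\alpha_{\delta'}$.

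The complex $\mathcal C^s(\Sigma)$ is connected for $g\ge3$; see \cite{putman-conn}. Hence $\alpha_\delta$ is independent of $\delta$. Since $f*\alpha_\delta=\alpha_{f(\delta)}$ for $f\in\I$, this proves the claim.

To finish, we let $\chi$ vary. Claim 2 says that $z(f)=\alpha_\chi-f\cdot\alpha_\chi$ for all $f\in\I$. So for any two choices $\chi,\chi'$, the difference $\alpha_\chi-\alpha_{\chi'}$ is an invariant element of $\prod_\lambda A_\lambda$. If $\chi$ and $\chi'$ are linearly independent, then its support omits every $\lambda$ on which both are large, so the difference is zero. Since $\Lambda$ has rank $14$, any two choices are independent of some third choice. Thus $\alpha=\alpha_\chi$ does not depend on $\chi$.

Every injective $\chi$ is now bounded above on $\supp\alpha$. Such $\chi$ span $\Hom(\Lambda,\R)$, and they are closed under change of sign. So $\supp\alpha$ is finite. Therefore $\alpha\in A$, and $z$ is a coboundary.
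\end{proof}

\end{document}
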